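\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title[A Chevalley--Warning theorem for finite groups]
{A Chevalley--Warning theorem for finite groups and the length of programs for conjunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Chevalley--Warning type over an arbitrary finite group $\G$,
with the degree replaced by the number of occurrences of a variable.
If $r$ equations have at least $(4|\G|k)^{6k}r$ variables, each occurring at most $k$ times,
then their solution is never unique, even if every variable is confined to two values.
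It follows that permutation branching programs of bounded width need length
$\Omega(n\log n/\log\log n)$ to compute the conjunction of $n$ bits.
This improves the bound $\Omega(n\log\log n)$ of Cai and Lipton.
It also follows that an equation of length $L$ over any fixed finite group
can be solved in deterministic time $2^{O(L\log\log L/\log L)}$.
\end{abstract}

\maketitle

\section{Introduction}

By the Chevalley--Warning theorem, a few polynomial equations of small degree
over a finite field cannot single out one point in a space of large dimension.
This paper asks how short a system of equations over a finite group can be
if it does single out one point.

Let $\G$ be a finite group and let $A$ be a finite set.
A \emph{program} over $\G$ in variables $x_1,\dots,x_n$ ranging over $A$ is a product
\[
P=\varphi_1(x_{i_1})\,\varphi_2(x_{i_2})\cdots\varphi_L(x_{i_L}),
\qquad \varphi_t\colon A\to\G .
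\]
Its \emph{length} is $L$, and its $t$-th factor is an \emph{occurrence} of $x_{i_t}$.
For $A=\{0,1\}$ and $\G$ the symmetric group of degree $w$,
these are the permutation branching programs of width $w$.
Such a program computes a Boolean function once a subset of $\G$ is declared accepting.
For $A=\G$, programs include the \emph{group expressions},
the products of variables, their inverses and constants.
The \emph{equation solvability problem} asks whether two expressions agree on some substitution,
and the \emph{equivalence problem} asks whether they agree on all of them.

Barrington \cite{Bar} proved that programs of polynomial length over any nonsolvable group
compute all of $\mathrm{NC}^1$. The essential step is to compute conjunctions.
Over a nilpotent group, in contrast, conjunctions of large arity cannot be computed at all \cite{BST}.
Lower bounds that hold for \emph{every} finite group are much weaker.
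Cai and Lipton \cite{CL} proved that a permutation branching program of bounded width
for $x_1\wedge\dots\wedge x_n$ has length $\Omega(n\log\log n)$.
Barrington and Straubing \cite{BS} gave a Ramsey-type method
that yields bounds of this order for several problems.
The bounds of order $n\log n$ in \cite{AM,BPRS} concern functions such as majority.
They hold for all branching programs of bounded width,
so they cannot apply to the conjunction, which has such a program of length $n$.
We know of no bound better than $n\log\log n$ for the conjunction over all finite groups.

Lower bounds of this kind lead to algorithms, because they show that
a solvable equation has a solution with few nontrivial coordinates \cite{BMMTT,GR}.
Goldmann and Russell \cite{GR} showed that equation solvability
is in polynomial time for nilpotent groups and is NP-complete for nonsolvable ones.
Horv\'ath \cite{Hor} gave a direct proof for nilpotent groups by Ramsey's theorem.
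The equivalence problem is coNP-complete for nonsolvable groups \cite{HLMS}.

Our main theorem makes no assumption on the group.
For $a,b\in A^n$ and a set $S$ of variables, let $a[S\leftarrow b]$ be the substitution
that agrees with $b$ on $S$ and with $a$ elsewhere.

\begin{theo}\label{main}
Let $\G$ be a finite group of order $g\geq2$, and let $r,k\geq1$ be integers.
Let $P_1,\dots,P_r$ be programs over $\G$.
Let $Y$ be a set of variables, each occurring at most $k$ times in these programs altogether,
and assume that
\[
|Y|\geq(4gk)^{6k}\,r .
\]
Then for all $a,b\in A^n$ there is a nonempty set $S\subseteq Y$ such that
\[
P_i\bigl(a[S\leftarrow b]\bigr)=P_i(a)\qquad(1\leq i\leq r).
\]
\end{theo}

The linear dependence on $r$ is best possible, since $r$ equations can fix $r$ variables.
For nonsolvable groups the bound must grow with $k$, by Barrington's theorem.
The case $k=2$ is a noncommutative analogue of the theorem of Alon, Friedland and Kalai
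\cite{AFK} on subgraphs whose degrees are all divisible by a given number.

Our first application is the lower bound. Throughout, $\log$ has base two.

\begin{theo}\label{and}
Let $\G$ have order $g\geq2$, and let $n\geq2r$.
Let $P_1,\dots,P_r$ be programs over $\G$ in $n$ Boolean variables.
Assume that the tuple $(P_1,\dots,P_r)$ takes some value at exactly one input.
Then the total length of the programs is at least
\[
\frac{n\,\log(n/2r)}{12\,\log(4g\log n)} .
\]
In particular, a permutation branching program of bounded width that computes
$x_1\wedge\dots\wedge x_n$ has length $\Omega(n\log n/\log\log n)$,
whatever its accepting set is.
\end{theo}

The order of this bound does not change if the group has size $(\log n)^{O(1)}$,
or if the outputs of $n^{1-\varepsilon}$ programs may be combined by an arbitrary function.
Our second application is algorithmic.

\begin{theo}\label{alg}
Fix a finite group $\G$, and let $L$ denote the length of the input.
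\begin{enumerate}
\item The equation solvability problem and the equivalence problem over $\G$
can be decided in deterministic time $2^{O(L\log\log L/\log L)}$.
\item For each fixed $k$, the solvability of a system of $r$ equations over $\G$,
in which every variable occurs at most $k$ times,
can be decided in deterministic time $L^{O(r)}$.
\end{enumerate}
\end{theo}

Thus a single equation with boundedly many occurrences of each variable
can be solved in polynomial time even over a nonsolvable group.

These results do not determine the length needed for the conjunction.
We do not obtain a bound $n^{1+\varepsilon}$ with $\varepsilon=\varepsilon(\G)>0$.
Such a bound would follow if the factor $(4gk)^{6k}$ in Theorem~\ref{main}
could be replaced by a polynomial in $k$.

As in the earlier Ramsey-type arguments, we look for variables whose contributions
line up into powers of single group elements.
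However, we do not require the variables to be read in a common order.
We cut the programs into intervals and keep only variables that make equal contributions
in each interval where they occur.
If many of these variables do not interleave, an Abelian zero-sum theorem finishes the proof.
Otherwise a few more cuts separate further occurrences of many variables,
and this can happen fewer than $k$ times.
Cutting a program while discarding variables is familiar from \cite{AM,BPRS}.
Our way of finding the cuts follows Alon's use of Tur\'an's theorem
for piercing unions of intervals \cite{Alon}.

Section~\ref{prel} contains a normal form, the two classical results that we need, and our terminology.
Theorem~\ref{main} is proved in Section~\ref{proof}.
Theorems~\ref{and} and~\ref{alg} are deduced from it in Section~\ref{appl}.

\section{Preliminaries}\label{prel}

\subsection{A normal form}\label{normal}

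Fix $a,b\in A^n$ and a program $P=\prod_{t=1}^L\varphi_t(x_{i_t})$. Put
\[
c_t=\varphi_t(a_{i_t}),\qquad p_t=c_1\cdots c_t,\qquad
h_t=p_{t-1}\,\varphi_t(b_{i_t})\,c_t^{-1}\,p_{t-1}^{-1},
\]
where $p_0=1$. For any $d_1,\dots,d_L\in\G$, telescoping gives
\[
\prod_{t=1}^L d_tc_t=\Bigl(\prod_{t=1}^L p_{t-1}d_tp_{t-1}^{-1}\Bigr)p_L .
\]
Take $d_t=\varphi_t(b_{i_t})c_t^{-1}$ if $x_{i_t}\in S$, and $d_t=1$ otherwise. Then
\begin{equation}\label{nf}
P\bigl(a[S\leftarrow b]\bigr)=\Bigl(\prod_{t\colon x_{i_t}\in S}h_t\Bigr)P(a).
\end{equation}
Here and below, products are taken in increasing order of $t$.

Given several programs, we apply this to each of them, write them one after another,
and number all their positions consecutively.
Every position $t$ then belongs to one variable and carries one element $h_t\in\G$.
Every program occupies an interval of positions.

\subsection{Two classical results}

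The following estimate for the Davenport constant is due to van Emde Boas and Kruyswijk.
A proof can be found in \cite[Theorem~1.1]{AGP}.

\begin{theo}\label{dav}
Let $H$ be a finite Abelian group of exponent $m$.
Every sequence of at least $m\bigl(1+\ln(|H|/m)\bigr)$ elements of $H$
has a nonempty subsequence with sum zero.
\end{theo}

Since $g(1+(M-1)\ln g)\leq g^2M$, the theorem applies to any sequence of $g^2M$ elements of $\Zb_g^M$.
We also use Tur\'an's theorem in the following form.

\begin{theo}\label{turan}
A graph with $w$ vertices and average degree $d$
has an independent set of size at least $w/(d+1)$.
\end{theo}

\subsection{Cells, pieces and configurations}

From now until the end of Section~\ref{proof} we use the notation of Theorem~\ref{main},
and the positions and elements $h_t$ of Section~\ref{normal}.

A \emph{subdivision} is a partition $\C$ of the positions into nonempty intervals,
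called \emph{cells}, such that each cell lies within one program.
If a variable $v$ has positions in a cell $C$, then the set of all its positions in $C$
is the \emph{piece} of $v$ in $C$.
The \emph{value} of a piece is the product of the elements $h_t$ over its positions.
Its \emph{span} is the smallest interval containing it.
Different pieces of one variable lie in different cells,
and a variable of $Y$ has at most $k$ pieces.

A variable $u$ \emph{enters} a variable $v\neq u$
if some position of $u$ lies in the span of a piece of $v$.
Such a position lies strictly between two positions of that piece.
Two variables \emph{cross} if one of them enters the other.
If two intervals meet, then one of them contains an endpoint of the other.
Hence the pieces of two variables that do not cross have disjoint spans.

A \emph{configuration of level $j$} is a triple $(V,\C,\gamma)$,
where $V\subseteq Y$ is nonempty, $\C$ is a subdivision and $\gamma\colon\C\to\G$ is a map,
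such that
\begin{itemize}
\item every variable of $V$ has exactly $j$ pieces;
\item whenever a variable of $V$ has a piece in a cell $C$, this piece has value $\gamma(C)$.
\end{itemize}
We call $\gamma(C)$ the \emph{colour} of $C$,
and $|V|/|\C|$ the \emph{ratio} of the configuration.
The level of a configuration is at most $k$.

\section{Equations with few occurrences of each variable}\label{proof}

We show that a configuration of large ratio either yields the set $S$
or can be refined to a configuration of higher level.
The first lemma treats the former case.

\begin{lem}\label{finish}
Let $(V,\C,\gamma)$ be a configuration.
If $V$ contains $g^2|\C|$ variables no two of which cross,
then the conclusion of Theorem~\ref{main} holds.
\end{lem}

\begin{proof}
Assign to each of these variables the vector in $\Zb_g^{\C}$
that is $1$ at the cells where the variable has a piece and $0$ elsewhere.
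By Theorem~\ref{dav}, there is a nonempty set $S$ of these variables whose vectors sum to zero.
So for every cell $C$, the number $m_C$ of variables of $S$ with a piece in $C$ is divisible by $g$.

These $m_C$ pieces have pairwise disjoint spans, so they follow one another within $C$.
Each has value $\gamma(C)$. Therefore
\[
\prod_{t\in C\colon x_{i_t}\in S}h_t=\gamma(C)^{m_C}=1 .
\]
Every program is a union of consecutive cells.
Thus \eqref{nf} gives $P_i(a[S\leftarrow b])=P_i(a)$ for all $i$.
\end{proof}

When Lemma~\ref{finish} does not apply, a small set of variables enters half of $V$.

\begin{lem}\label{cuts}
Let $(V,\C,\gamma)$ be a configuration, and let $T$ be a positive integer with $|V|\geq4T$.
Assume that among any $T$ variables of $V$ some two cross.
Then there is a set $U\subseteq V$ with $|U|\leq4T$
such that at least $|V|/2$ variables of $V$ are entered by a member of $U$.
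\end{lem}

\begin{proof}
We build $U$ one variable at a time, starting from the empty set.
Let $W$ be the set of variables of $V$ not yet entered by a member of $U$,
and assume that $w=|W|>|V|/2$. Then $w\geq2T$.

Join two variables of $W$ if they cross.
This graph has no independent set of size $T$.
By Theorem~\ref{turan}, its average degree is at least $w/T-1\geq w/(2T)$,
so it has at least $w^2/(4T)$ edges.
On each edge, one endpoint enters the other.
Hence some $u\in W$ enters at least $w/(4T)\geq|V|/(8T)$ variables of $W$.
We add $u$ to $U$.

Each step decreases $|W|$ by at least $|V|/(8T)$.
After at most $4T$ steps we have $|W|\leq|V|/2$.
\end{proof}

We now cut at the positions of $U$.
Pieces that are split acquire new values, so the cells have to be coloured again.
We change only a small random fraction of the colours.
In this way the loss depends on the number of new pieces, not on the number of all pieces.
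Put
\[
B=240\,g^4k^3 .
\]

\begin{lem}\label{refine}
Let $(V,\C,\gamma)$ be a configuration of level $j$ and ratio $\rho\geq4g^2$.
Assume that among any $g^2|\C|$ variables of $V$ some two cross.
Then, for some $s\geq1$, there is a configuration of level $j+s$ and ratio at least $\rho B^{-s}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{cuts} with $T=g^2|\C|$.
Let $\C'$ be obtained from $\C$ by cutting immediately after every position of every variable of $U$.
There are at most $4Tk$ such positions, so
\begin{equation}\label{cells}
|\C'|\leq(1+4g^2k)\,|\C|\leq5g^2k\,|\C| .
\end{equation}

If $v$ is entered by a member of $U$, then one of the new cuts splits a piece of $v$.
So at least $|V|/2$ variables of $V$ have more than $j$ pieces with respect to $\C'$.
Let $V_s$ be the set of variables of $V$ that have exactly $j+s$ pieces with respect to $\C'$.
Since $\sum_{s\geq1}2^{-s}=1$, we can fix $s\geq1$ with
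\[
|V_s|\geq2^{-s-1}|V| .
\]

Colour the cells of $\C'$ independently at random, as follows.
With probability $k/(k+1)$, a cell inherits the colour of the cell of $\C$ that contains it.
Otherwise it receives a uniformly random element of $\G$.
Call $v\in V_s$ \emph{good} if the value of each of its pieces equals the colour of its cell in $\C'$.

Fix $v\in V_s$, and suppose that $q$ of its old pieces were split.
Then $q\leq s$, and these pieces were replaced by $q+s\leq2s$ new ones.
The cell of each new piece receives the required colour with probability at least
\[
\frac1{(k+1)g}\geq\frac1{2gk}.
\]
Each of the remaining pieces, of which there are at most $k$, has kept its value.
Its cell has the required colour whenever that colour is inherited.
The pieces of $v$ lie in different cells, so all these events are independent.
Therefore
\[
\Pr[\,v\text{ is good}\,]\geq\Bigl(\frac k{k+1}\Bigr)^{k}(2gk)^{-2s}\geq\frac13\,(2gk)^{-2s}.
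\]

By averaging, there is a colouring $\gamma'$ whose set $V'$ of good variables satisfies
\[
|V'|\geq\frac{|V|}{6\cdot2^{s}\,(2gk)^{2s}}\geq\frac{|V|}{(48g^2k^2)^{s}} .
\]
In particular $V'$ is nonempty, so $(V',\C',\gamma')$ is a configuration of level $j+s$.
By \eqref{cells}, its ratio is at least
\[
\frac{\rho}{5g^2k\,(48g^2k^2)^s}\geq\rho B^{-s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If some variable of $Y$ does not occur, let $S$ consist of this variable.
So assume that all variables of $Y$ occur.
Since $4g^2B=960g^6k^3\leq(4gk)^6$, the hypothesis gives
\[
|Y|/r\geq(4g^2B)^k\geq4g^2B^k .
\]
Call a configuration of level $j$ \emph{large} if its ratio is at least $4g^2B^{k-j}$.

We first construct a large configuration.
Let the cells be the nonempty programs, so that there are at most $r$ cells.
For some $j\geq1$, at least $2^{-j}|Y|$ variables of $Y$ have exactly $j$ pieces.
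Colour the cells independently and uniformly.
For each of these variables, the values of all its pieces agree with the colours
with probability $g^{-j}$.
Hence there is a configuration of level $j$ with ratio at least
\[
(2g)^{-j}\,|Y|/r\geq4g^2B^{k-j}.
\]

Levels are at most $k$, so there is a large configuration $(V,\C,\gamma)$ of maximal level.
Its ratio is at least $4g^2$.
If among any $g^2|\C|$ variables of $V$ some two crossed,
then Lemma~\ref{refine} would give a large configuration of higher level.
So $V$ contains $g^2|\C|$ variables no two of which cross,
and Lemma~\ref{finish} completes the proof.
\end{proof}

\section{Conjunctions and the equation solvability problem}\label{appl}

\begin{proof}[Proof of Theorem~\ref{and}]
Let $L$ be the total length.
Let $a\in\{0,1\}^n$ be an input at which $(P_1,\dots,P_r)$ takes a value
that it takes nowhere else, and let $b$ be the complement of $a$.
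Every variable must occur, so $L\geq n$.

Put $k=\lfloor2L/n\rfloor$, and let $Y$ be the set of variables that occur at most $k$ times.
Every other variable occurs more than $2L/n$ times, so $|Y|\geq n/2$.
We have $a[S\leftarrow b]\neq a$ for all nonempty $S$.
Hence the conclusion of Theorem~\ref{main} fails, and
\[
n/2<(4gk)^{6k}r .
\]
If $k\leq\log n$, taking logarithms gives
\[
k\geq\frac{\log(n/2r)}{6\log(4g\log n)} .
\]
If $k>\log n$, this inequality holds trivially.
The bound now follows from $L\geq nk/2$.

A program that computes the conjunction accepts only the input $(1,\dots,1)$.
Its value at that input is therefore taken nowhere else.
So the last statement of the theorem is the case $r=1$.
\end{proof}

For the algorithms, we show that all values of a tuple of expressions
are already attained on a small, explicit set of substitutions.

\begin{lem}\label{sparse}
Let $f_1,\dots,f_r$ be expressions over a group $\G$ of order $g\geq2$, and let $k\geq1$.
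Call a variable light if it occurs at most $k$ times in these expressions altogether.
Then every value of $(f_1,\dots,f_r)$ is attained by a substitution in which
fewer than $(4gk)^{6k}r$ light variables differ from $1$.
\end{lem}

\begin{proof}
Expressions without variables may be ignored.
Each of the others becomes a program with $A=\G$
when its constants are absorbed into neighbouring occurrences of variables.

Among the substitutions that attain a given value, choose $a$ so that
the set $Y$ of light variables different from $1$ is as small as possible.
If $|Y|\geq(4gk)^{6k}r$, apply Theorem~\ref{main} with $b=(1,\dots,1)$.
The substitution $a[S\leftarrow b]$ attains the same value
and has fewer light variables different from $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
We may assume that $g=|\G|\geq2$ and that the equations have the form $f_i=1$.
Put $N=(4gk)^{6k}r$.
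There are at most $L$ variables, and at most $L/k$ of them are not light.
So the substitutions described in Lemma~\ref{sparse} number at most
\[
g^{L/k}\,(gL)^{N},
\]
and they can be listed in polynomial time each.
Evaluating $(f_1,\dots,f_r)$ on all of them gives the complete set of its values.

In part (2) all variables are light, so the factor $g^{L/k}$ is absent.
Since $N=O(r)$, the running time is $L^{O(r)}$.

In part (1) we have $r=1$, and we choose
\[
k=\Bigl\lfloor\frac{\log L}{13\log\log L}\Bigr\rfloor .
\]
For large $L$ we have $k\geq1$ and $6k\log(4gk)\leq\frac12\log L$, so $N\leq\sqrt L$.
The running time is then at most
\[
g^{L/k}\,(gL)^{\sqrt L}\,L^{O(1)}=2^{O(L\log\log L/\log L)} .
\]
The equation $f_1=1$ is solvable exactly when $1$ is among the values found.
It holds for all substitutions exactly when $1$ is the only value found.
\end{proof}

\begin{thebibliography}{99}

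\bibitem{AGP}
W.~R. Alford, A.~Granville and C.~Pomerance,
There are infinitely many Carmichael numbers,
\emph{Ann. of Math.} 139 (1994), 703--722.

\bibitem{Alon}
N.~Alon,
Piercing $d$-intervals,
\emph{Discrete Comput. Geom.} 19 (1998), 333--334.

\bibitem{AFK}
N.~Alon, S.~Friedland and G.~Kalai,
Regular subgraphs of almost regular graphs,
\emph{J. Combin. Theory Ser. B} 37 (1984), 79--91.

\bibitem{AM}
N.~Alon and W.~Maass,
Meanders and their applications in lower bounds arguments,
\emph{J. Comput. System Sci.} 37 (1988), 118--129.

\bibitem{BPRS}
L.~Babai, P.~Pudl\'ak, V.~R\"odl and E.~Szemer\'edi,
Lower bounds to the complexity of symmetric Boolean functions,
\emph{Theoret. Comput. Sci.} 74 (1990), 313--323.

\bibitem{Bar}
D.~A. Barrington,
Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$,
\emph{J. Comput. System Sci.} 38 (1989), 150--164.

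\bibitem{BMMTT}
D.~A.~M. Barrington, P.~McKenzie, C.~Moore, P.~Tesson and D.~Th\'erien,
Equation satisfiability and program satisfiability for finite monoids,
in: \emph{MFCS 2000}, Lecture Notes in Comput. Sci. 1893, 172--181.

\bibitem{BS}
D.~A.~M. Barrington and H.~Straubing,
Superlinear lower bounds for bounded-width branching programs,
\emph{J. Comput. System Sci.} 50 (1995), 374--381.

\bibitem{BST}
D.~A.~M. Barrington, H.~Straubing and D.~Th\'erien,
Non-uniform automata over groups,
\emph{Inform. and Comput.} 89 (1990), 109--132.

\bibitem{CL}
J.-Y. Cai and R.~J. Lipton,
Subquadratic simulations of balanced formulae by branching programs,
\emph{SIAM J. Comput.} 23 (1994), 563--572.

\bibitem{GR}
M.~Goldmann and A.~Russell,
The complexity of solving equations over finite groups,
\emph{Inform. and Comput.} 178 (2002), 253--262.

\bibitem{Hor}
G.~Horv\'ath,
The complexity of the equivalence and equation solvability problems over nilpotent rings and groups,
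\emph{Algebra Universalis} 66 (2011), 391--403.

\bibitem{HLMS}
G.~Horv\'ath, J.~Lawrence, L.~M\'erai and Cs.~Szab\'o,
The complexity of the equivalence problem for nonsolvable groups,
\emph{Bull. Lond. Math. Soc.} 39 (2007), 433--438.

\end{thebibliography}

\end{document}
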